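# Min-max correlation clustering on general graphs: an $n^\varepsilon$-approximation, and no constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Min-max correlation clustering asks for a partition of a weighted signed graph that minimizes the largest weight of misclassified edges at a vertex. It contains the vertex-wise min-max versions of $s$–$t$ cut, multiway cut and multicut. The best known bounds were an $O(\sqrt n)$-approximation and NP-hardness of factors below 2. We show that no fixed power of $n$ is necessary and, unless P = NP, no constant is achievable. We give a randomized polynomial-time $O(n^\varepsilon)$-approximation for every $\varepsilon>0$, and a $2^{O(\sqrt{\log n\log\log n})}$-approximation in quasi-polynomial time. Both work for every symmetric norm of the disagreement vector. We also prove that a $(\log n)^{\Omega(1)}$-approximation is NP-hard, already for $s$–$t$ cuts in unweighted graphs.

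## 1. Introduction

An instance of correlation clustering is an $n$-vertex graph with positive edge weights $w_e$ and a sign on each edge. Given a partition of the vertices, a positive edge *disagrees* if its ends are in different parts. A negative edge disagrees if its ends are in the same part. Let $z(v)$ be the total weight of the disagreeing edges at $v$.

*Min-max correlation clustering*, introduced by Puleo and Milenkovic [PM16], minimizes $\max_v z(v)$. More generally, one can minimize $f(z)$ for a *symmetric norm* $f$, that is, a norm invariant under permutations and sign changes of the coordinates. We assume that $f$ can be evaluated in polynomial time. Evaluation within a constant factor would change only our constants.

We also allow a list of vertex pairs that must be separated. If all edges are positive, this gives min-max multicut and multiway cut. With a single pair it gives *min-max $s$–$t$ cut*: find an $s$–$t$ cut minimizing the largest weight of cut edges at a vertex.

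### Previous results

Unweighted complete graphs admit constant-factor approximations [PM16, CGS17, KMZ19]. For general graphs the best known results were as follows.

* Charikar, Gupta and Schwartz [CGS17] gave an $O(\sqrt n)$-approximation for the min-max objective. This was also the best ratio for min-max $s$–$t$ cut. They showed that the natural LP and SDP have integrality gap $n/2$.
* Kalhan, Makarychev and Zhou [KMZ19] gave an $\tilde O(n^{1/2-1/(2q)})$-approximation for the $\ell_q$ norm, and a nearly matching integrality gap for their relaxation.
* The same authors proved that approximating min-max $s$–$t$ cut within a factor below 2 is NP-hard.

The gap between 2 and $\sqrt n$ is still reported as the state of the art in August 2026 [RSDON26].

### New results

**Theorem 1.** For every integer $\ell\ge1$ and every symmetric norm, correlation clustering on general weighted graphs has a Las Vegas approximation algorithm with ratio $n^{8/\ell}(\log n)^{O(\ell)}$. Its expected running time is $n^{O(\ell)}$ times a polynomial in the input length. In particular, it achieves

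* ratio $O(n^\varepsilon)$ in polynomial time, for every fixed $\varepsilon>0$;
* ratio $2^{O(\sqrt{\log n\log\log n})}$ in quasi-polynomial time, with $\ell=\lceil\sqrt{\log n/\log\log n}\,\rceil$.

The same holds for $s$–$t$ cut, multiway cut and multicut.

This improves the previous ratio for $\ell_\infty$ and for $\ell_q$ with any fixed $q>1$.

**Theorem 2.** There is a constant $\kappa>0$ such that the following statements hold for min-max $s$–$t$ cut and for min-max correlation clustering, even on simple graphs with unit weights.

1. Unless P = NP, there is no polynomial-time $(\log n)^\kappa$-approximation.
2. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, there is no polynomial-time $\kappa\sqrt{\log n/\log\log n}$-approximation.

We do not determine the exact ratio between these bounds. In particular, the existence of a polylogarithmic approximation remains open.

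Theorem 1 follows from a result about *scenario multicut*. The input is an undirected graph $G=(V,E)$, a set $\Pi$ of pairs of distinct vertices, and $K$ cost vectors $c_1,\dots,c_K\in\mathbb Q_{\ge0}^E$, called scenarios. The goal is to delete a set $X\subseteq E$ that disconnects every pair in $\Pi$ and minimizes $\max_k c_k(X)$. Let $N=|V|+|E|$.

**Theorem 3.** There is an absolute constant $C$ such that, for every $\ell\ge1$, scenario multicut has a Las Vegas algorithm with ratio
$$N^{4/\ell}(C\log N)^{2\ell+1}\log(2K).$$
Its expected running time is $N^{O(\ell)}$ times a polynomial in the input length.

For a single pair, the standard guarantee is the factor $K$ obtained by summing the scenarios (see [ABV09]). That case is hard to approximate within $\log^{1-\varepsilon}K$ unless NP has quasi-polynomial-time algorithms [KZ09].

### Ideas and credit

We treat each vertex as a cost scenario and build on the approach of Kasperski and Zieliński [KZ10] to min-max spanning trees.

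Their key idea is to encode Label Cover with one scenario for each tuple of pairwise inconsistent label choices. An honest labeling pays at most 1 in each scenario, and a cheap solution yields short lists of labels. Our scenarios are more restricted, because all edges of a scenario must meet at one vertex. We therefore use tuples of pairwise disjoint *sets* of labels, and add a second family of tuples that shrinks these sets. The decoding adapts Nisan's bound on certificate complexity in terms of block sensitivity [Nis91].

Their algorithm guesses the optimum, forbids any edge that alone exceeds the guess, and combines independent random choices using a Chernoff bound. For cuts, one random choice affects many edges at once. We strengthen the pruning rule: *conditioned on any few pairs being separated, the fractional cost must still be within the guess.* These are Sherali–Adams constraints [SA90], and Li, Xu and Zhang [LXZ24] used similar conditional constraints for robust paths.

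The new algorithmic ingredient is a recursion that makes these constraints useful in arbitrary graphs. Sparse regions of the metric split into smaller subproblems. Dense regions are covered by few landmarks. Conditioning on pairs of landmarks gives a new metric of bounded cost, which limits the effect of the next random choice. The step that resamples a partition until its boundary is small comes from [KMZ19].

## 2. The relaxation

For a pseudometric $d$ on $V$, let $B_d(v,r)$ be the closed ball, and write $d(e)=d(u,v)$ for $e=uv$. For $F\subseteq E$ and $U\subseteq V$, let $F[U]$ be the set of edges of $F$ with both ends in $U$. Put
$$c_k(F,d)=\sum_{e\in F}c_k(e)d(e),\qquad \|d\|=\max_k c_k(E,d).$$

Fix a guess $T>0$. The LP has a variable $y_I$ for every set $I$ of at most $\ell+1$ unordered pairs of distinct vertices. Its intended meaning is that all pairs in $I$ are separated. For $|I|\le\ell$, define $d_I(u,v)=y_{I\cup\{uv\}}$ for $u\ne v$, and $d_I(u,u)=0$. The constraints are:

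* **(L1)** $y_\emptyset=1$, and $d_\emptyset(u,v)=1$ for every $uv\in\Pi$.
* **(L2)** $0\le y_J\le y_I$ whenever $I\subseteq J$.
* **(L3)** Every $d_I$ satisfies the triangle inequality.
* **(L4)** $c_k(E,d_I)\le T y_I$ for every $k$ and every $I$ with $|I|\le\ell$.

The LP is feasible if $T\ge\mathrm{OPT}$. Take an optimal solution $X^*$. Set $y_I=1$ if every pair in $I$ is disconnected in $G-X^*$, and $y_I=0$ otherwise. Then $d_I=y_I d_\emptyset$, and $d_\emptyset$ is a pseudometric that vanishes on edges outside $X^*$. All constraints follow.

If the edges that cost zero in every scenario form a multicut, we return them. Otherwise OPT is at least the smallest positive cost. We start $T$ at that value and double it until the LP is feasible. Then $T\le2\,\mathrm{OPT}$. Fix a feasible solution, and scale the costs so that $T=1$.

A **level-$j$ metric**, for $0\le j\le\ell$, is a pointwise maximum of finitely many terms $\alpha d_I$ with $\alpha>0$ and $|I|\le\ell-j$. The empty maximum is zero. Each such function is a pseudometric, and we store it as its list of terms. Level-$j$ metrics are closed under maxima and positive scaling. For $j\geq1$, a level-$j$ metric is also a level-$(j-1)$ metric.

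**Lemma 4 (conditioning).** Let $d$ be a level-$j$ metric with $j\ge1$, and suppose $d(a,b)>0$. One can compute a level-$(j-1)$ metric $h_{ab}$, consisting of a single term, such that
$$h_{ab}(a,b)=1,\qquad h_{ab}\le \frac{d}{d(a,b)},\qquad \|h_{ab}\|\le1.$$

*Proof.* Choose a term $\alpha d_I$ that attains the maximum at $(a,b)$, and let $J=I\cup\{ab\}$. Then $\alpha y_J=d(a,b)>0$. Put $h_{ab}=d_J/y_J$.

The first claim holds because $d_J(a,b)=y_J$. By (L2) we have $d_J\le d_I\le d/\alpha$, which gives the second. The third is (L4). ∎

## 3. Rounding: proof of Theorem 3

We use the following standard result ([FRT04]; it is stated in this form in [KMZ19]). It extends to pseudometrics by identifying points at distance zero.

**Padded partitions.** There is an integer $\beta=O(\log N)$, $\beta\geq1$, with the following property. For every pseudometric $d$ on at most $N$ points and every $\Delta>0$, one can sample in polynomial time a partition into clusters of diameter at most $\Delta$ such that, for all $v$ and $r>0$,
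$$\Pr[B_d(v,r)\text{ is not contained in one cluster}]\le\beta r/\Delta.$$

Say that $X\subseteq F$ **shatters** $(F,d)$ if every component of $(V,F\setminus X)$ has $d$-diameter at most 1. By (L1), any set that shatters $(E,2d_\emptyset)$ is a multicut.

**Lemma 5 (trapping).** Let $r>0$ and $B_d(v,2r)\subseteq U$. Suppose that $X\subseteq F$ contains every $e\in F$ with $d(e)>r$, and that $X\cap F[U]$ shatters $(F[U],d/r)$. Then the component of $v$ in $(V,F\setminus X)$ lies in $B_d(v,r)$.

*Proof.* Otherwise, follow a path in $F\setminus X$ from $v$ to its first vertex $u$ outside $B_d(v,r)$. The last edge has length at most $r$, so the whole path lies in $B_d(v,2r)\subseteq U$. Hence $u$ and $v$ are connected in $F[U]\setminus X$, although $d(u,v)/r>1$. This is a contradiction. ∎

### 3.1 The procedure

Set
$$D=\lfloor N^{1/\ell}\rfloor+1,\qquad p=\lceil\log_2N\rceil+1,\qquad \tau=\frac1{64\beta},\qquad \sigma=\frac1{24\beta D}.$$

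The procedure $\mathrm{Round}(j,F,d)$ requires a level-$j$ metric $d$ and an edge set $F$ with $|F|<D^j$. The algorithm calls $\mathrm{Round}(\ell,E,2d_\emptyset)$.

If $F=\emptyset$, the procedure returns $\emptyset$. This covers the case $j=0$. Otherwise, call a vertex $v$ **heavy** if $|F[B_d(v,1/16)]|\ge D^{j-1}$, and **light** if not. Then do the following.

1. **Cover the light vertices.** Sample $p$ independent padded partitions of $(V,d)$ with $\Delta=1/16$. Resample all of them until every ball $B_d(v,2\tau)$ is contained in a cluster of at least one. Let $\mathcal C$ be the family of those clusters $U$ of these partitions for which $|F[U]|<D^{j-1}$.

2. **Build a new metric.** Choose a maximal set $L$ of heavy vertices whose pairwise $d$-distances exceed $1/8$. Let $h$ be the maximum of the metrics $h_{ab}$ from Lemma 4, over all unordered pairs $a,b\in L$ with $d(a,b)\ge1/2$.

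3. **Choose a small boundary.** Sample a padded partition $\mathcal P$ of $(V,h)$ with $\Delta=1/4$. Let $W$ be the set of vertices $v$ for which $B_h(v,3\sigma)$ is not contained in one cluster. Resample until $|F[W]|<D^{j-1}$.

4. **Recurse.** Return the union $X$ of the following sets, using independent randomness in the recursive calls:
   * $X_0=\{e\in F: d(e)>\tau\text{ or }h(e)>\sigma\}$;
   * $\mathrm{Round}(j-1,F[U],d/\tau)$ for every $U\in\mathcal C$;
   * $\mathrm{Round}(j-1,F[W],h/\sigma)$.

By construction, every recursive call meets the requirements of the procedure.

**Lemma 6.** The metric $h$ has the following properties.

* (a) $h\le2d$.
* (b) $\|h\|\le D^2/2$.
* (c) If $u$ and $v$ are heavy and $d(u,v)>1$, then $h(u,v)\ge1/2$.

*Proof.* Part (a) follows from Lemma 4, because each pair used has $d(a,b)\ge1/2$.

The balls $B_d(a,1/16)$ for $a\in L$ are disjoint, and each contains at least $D^{j-1}$ edges of $F$. Thus $|L|<D$. So $h$ is at most a sum of fewer than $D^2/2$ metrics $h_{ab}$, each with $\|h_{ab}\|\le1$. This proves (b).

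For (c), maximality of $L$ gives $a,b\in L$ with $d(u,a)\le1/8$ and $d(v,b)\le1/8$. Then $d(a,b)>3/4$, so $h(a,b)\ge1$. By (a) and the triangle inequality, $h(u,v)\ge1-\frac14-\frac14=\frac12$. ∎

**Lemma 7.** Each attempt in Steps 1 and 3 succeeds with probability at least $1/2$. The accepted set $W$ satisfies $\Pr[e\in F[W]]\le1/D$ for every $e\in F$.

*Proof.* In Step 1, one partition splits a given ball with probability at most $32\beta\tau=1/2$. An attempt therefore fails with probability at most $N2^{-p}\le1/2$.

In one attempt of Step 3, a given vertex lies in $W$ with probability at most $12\beta\sigma=1/(2D)$. The same bound holds for the event $e\in F[W]$. Hence $\mathbb E|F[W]|<D^{j-1}/2$, and by Markov's inequality the attempt succeeds with probability at least $1/2$. Conditioning on success at most doubles the probability of any event. ∎

### 3.2 Correctness

**Lemma 8.** The output $X$ of $\mathrm{Round}(j,F,d)$ always shatters $(F,d)$.

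*Proof.* We use induction on $j$. The case $F=\emptyset$ is trivial. Let $Q$ be a component of $(V,F\setminus X)$.

Suppose first that $Q$ contains a light vertex $v$. Step 1 provides a cluster $U\supseteq B_d(v,2\tau)$. Its diameter is at most $1/16$, so $U\subseteq B_d(v,1/16)$. Since $v$ is light, $U\in\mathcal C$. The induction hypothesis and Lemma 5 give $Q\subseteq B_d(v,\tau)$. So $Q$ has $d$-diameter at most $2\tau\le1$.

Now suppose that all vertices of $Q$ are heavy. By Lemma 6(c), it suffices to show that $Q$ has $h$-diameter less than $1/2$. This holds if $Q$ lies in one cluster of $\mathcal P$.

Otherwise, some edge $uv\in F\setminus X$ inside $Q$ joins two clusters of $\mathcal P$. It is not in $X_0$, so $h(u,v)\le\sigma$. For every $x\in B_h(v,2\sigma)$, the ball $B_h(x,3\sigma)$ contains both $u$ and $v$, so $x\in W$. Thus $B_h(v,2\sigma)\subseteq W$. The induction hypothesis and Lemma 5, applied to $h$, give $Q\subseteq B_h(v,\sigma)$. So $Q$ has $h$-diameter at most $2\sigma<1/2$. ∎

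### 3.3 Cost

Let $\gamma=160\beta p$. Define $A_0=0$ and $A_j=\gamma(D+A_{j-1})$. This sequence increases, and $A_\ell\le2D\gamma^\ell$. Set
$$\lambda=\frac1{12\beta D^3A_\ell}.$$

**Lemma 9.** For every scenario $c=c_k$, the output $X$ of $\mathrm{Round}(j,F,d)$ satisfies
$$\mathbb E\,e^{\lambda c(X)}\le\exp\big(\lambda A_j\,c(F,d)\big).$$

*Proof.* We use induction on $j$. The case $F=\emptyset$ is trivial. Write $\mu=c(F,d)$. By Lemma 6(a),
$$c(X_0)\le\Big(\frac1\tau+\frac2\sigma\Big)\mu\le112\beta D\mu.$$
For every outcome of Step 1, each edge lies in at most $p$ of the sets $F[U]$. Hence
$$\sum_{U\in\mathcal C}c(F[U],d/\tau)\le64\beta p\mu.$$

Let $Z=c(F[W],h/\sigma)$. Lemmas 6 and 7 give
$$0\le Z\le\frac{\|h\|}{\sigma}\le12\beta D^3,\qquad \mathbb E Z\le\frac{2\mu}{D\sigma}=48\beta\mu.$$
The upper bound on $Z$ does not depend on how much $d$ was scaled up in earlier calls. This is the purpose of Step 2.

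It follows that $0\le\lambda A_{j-1}Z\le1$. Since $e^x\le1+2x$ on $[0,1]$,
$$\mathbb E\,e^{\lambda A_{j-1}Z}\le1+96\beta\lambda A_{j-1}\mu\le\exp(96\beta\lambda A_{j-1}\mu).$$

The cost of a union is at most the sum of the costs. Given the outcomes of Steps 1–3, the recursive calls are independent. Applying the induction hypothesis to each call and then averaging gives
$$
\begin{aligned}
\mathbb E\,e^{\lambda c(X)}
&\le\exp\big(\lambda\mu(112\beta D+64\beta pA_{j-1})\big)\cdot\mathbb E\,e^{\lambda A_{j-1}Z}\\
&\le\exp\big(\lambda\mu\,[112\beta D+(64\beta p+96\beta)A_{j-1}]\big)\\
&\le\exp(\lambda\mu A_j).\qquad∎
\end{aligned}
$$

**Proof of Theorem 3.** By Lemma 8, the top call returns a multicut $X$. By (L1) and (L4), $c_k(E,2d_\emptyset)\le2$. Lemma 9 and Markov's inequality give
$$\Pr\Big[c_k(X)>2A_\ell+\frac{\ln(2K)}\lambda\Big]\le\frac1{2K}.$$
So with probability at least $1/2$, every scenario has cost at most
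$$2A_\ell+12\beta D^3A_\ell\ln(2K)=O\big(\beta D^4\gamma^\ell\log(2K)\big).$$
We check this bound and repeat the rounding if it fails. The stated ratio follows from $D\le2N^{1/\ell}$, $\gamma=O(\log^2N)$ and $T\le2\,\mathrm{OPT}$.

The LP has $KN^{O(\ell)}$ variables and constraints. Each call passes an edge to at most $p+1$ children, so at depth $i$ there are at most $N(p+1)^i$ calls with nonempty $F$. Every metric used has at most $D^2$ terms. Each coefficient is a product of at most $\ell+1$ factors of the form $2$, $1/\tau$, $1/\sigma$ or $1/y_J$. By Lemma 7, each call makes $O(1)$ sampling attempts in expectation. This gives the stated running time. ∎

## 4. Correlation clustering: proof of Theorem 1

We combine the standard conversion of negative edges into multicut pairs [DEFI06] with a grouping of the vertices by the scale of their disagreement.

Let $\varphi(r)$ be the $f$-norm of a 0/1 vector with $r$ ones. Normalize $f$ so that $\varphi(1)=1$. Then $\varphi(r)\le r$. Recall that a symmetric norm is monotone on nonnegative vectors. After merging parallel edges of equal sign, there are $O(n^2)$ edges.

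If $\mathrm{OPT}=0$, the components of the positive edges form an optimal clustering. Otherwise $\min_e w_e\le\mathrm{OPT}\le2\sum_e w_e$. By trying successive doublings and keeping the best output, we may assume that we know $T$ with $\mathrm{OPT}\le T\le2\,\mathrm{OPT}$.

Let $m=\lceil\log_2n\rceil$. For $0\le i\le m$, put
$$\theta_i=T/2^i,\qquad n_i=\max\{r\le n:\theta_i\varphi(r)\le2T\}.$$
Then $n_i\ge1$ for all $i$, and $n_m=n$.

**The multicut instance.** Keep the original vertices and any pairs that must be separated. Replace each edge $e=uv$ by a *link*:

* If $e$ is positive, the link joins $u$ and $v$.
* If $e$ is negative, the link joins $u$ and a new vertex $v_e$, and we add the pair $\{v_e,v\}$ to $\Pi$.

A link consists of two internally disjoint paths between its ends, one for each $x\in\{u,v\}$. The path for $x$ has $m+1$ edges, named $(e,x,0),\dots,(e,x,m)$. A link is *broken* by $X$ if both paths contain an edge of $X$.

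For an edge set $X$, define
$$z_i(x)=\sum_{e:\,(e,x,i)\in X}w_e.$$
This is a nonnegative linear function of $X$. We use the scenarios
$$\frac{z_i(x)}{\theta_i}\quad\text{for all }x,i,\qquad\text{and}\qquad\frac{\sum_x z_i(x)}{\theta_i n_i}\quad\text{for all }i.$$
The instance has $N=O(n^2\log n)$ and $K=O(n\log n)$.

**Its optimum is at most 1.** Take an optimal clustering, with disagreement vector $z^*$. We have $z^*(x)\le f(z^*)\le T$. So we can define $i(x)$ as the largest $i\le m$ with $z^*(x)\le\theta_i$. For every disagreeing edge $e$ and each end $x$ of $e$, delete $(e,x,i(x))$.

This breaks exactly the links of the disagreeing edges. For each negative edge $e=uv$, put $v_e$ in the cluster of $u$ if $e$ agrees, and in a new singleton cluster otherwise. Every unbroken link then has both ends in one cluster, and every pair in $\Pi$ lies in two different clusters. So the deleted set is a multicut.

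The first family of scenarios costs at most 1 by the definition of $i(x)$. For the second family, suppose that $r$ vertices have $i(x)=i$. If $i<m$, each of them has $z^*(x)>\theta_i/2$. Then $\theta_i\varphi(r)/2\le f(z^*)\le T$, so $r\le n_i$. If $i=m$, then $r\le n=n_m$. In both cases $\sum_x z_i(x)\le\theta_i n_i$.

**Recovering a clustering.** Let $X$ be a multicut of cost at most $\alpha$ in every scenario. Cluster the original vertices by their components after deleting $X$. This separates all required pairs.

The link of a disagreeing positive edge is broken. If a negative edge $e=uv$ disagrees, then $u$ is connected to $v$ but $v_e$ is not, so its link is also broken. Hence the disagreement vector satisfies $z\le\sum_i z_i$ coordinatewise.

The vector $z_i/(\alpha\theta_i)$ lies in $\{\xi\in[0,1]^n:\sum_x\xi_x\le n_i\}$. This polytope is the convex hull of the 0/1 vectors with at most $n_i$ ones. Therefore $f(z_i)\le\alpha\theta_i\varphi(n_i)\le2\alpha T$, and
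$$f(z)\le4(m+1)\alpha\,\mathrm{OPT}.$$

Theorem 3 supplies $\alpha=n^{8/\ell}(\log n)^{O(\ell)}$. Taking $\ell=\lceil9/\varepsilon\rceil$ gives ratio $O(n^\varepsilon)$.

For $s$–$t$ cut and multiway cut, merge all clusters without a terminal into the cluster of one terminal. All edges are positive in these problems, so no disagreement increases. ∎

## 5. Hardness: proof of Theorem 2

A Label Cover instance consists of a bipartite graph with sides $U,U'$ and no isolated vertices, a nonempty alphabet $\Sigma_x$ for each vertex $x$, and a map $\pi_e:\Sigma_u\to\Sigma_v$ for each edge $e=uv$ with $u\in U$ and $v\in U'$. A labeling $(a_x)$ satisfies $e$ if $\pi_e(a_u)=a_v$. The *value* is the largest fraction of edges satisfied by a labeling. Let $M$ be the number of vertices plus edges, and let $R$ be the largest alphabet size.

We use two known reductions. Each takes a 3SAT formula of size $\nu$ and a parameter $0<\eta\le1/2$, which may depend on $\nu$. The resulting instance has value 1 if the formula is satisfiable, and at most $\eta$ otherwise. Each runs in time polynomial in $\nu$ and in the stated bounds on $M$ and $R$.

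* Moshkovitz and Raz [MR10]: $M\le\nu^{1+o(1)}(1/\eta)^{O(1)}$ and $\log R\le(1/\eta)^{O(1)}$.
* The PCP theorem with parallel repetition [ALMSS98, Raz98]: $M\le\nu^{O(\log(1/\eta))}$ and $R\le(1/\eta)^{O(1)}$.

**Proposition 10.** Given a Label Cover instance and an integer $g\ge1$, one can construct an unweighted simple graph with terminals $s,t$ that has the following properties. Its size is at most $M(R+1)^{O(g^2)}$, and the construction takes time polynomial in this bound.

* If the value is 1, some $s$–$t$ cut has at most one cut edge at each vertex.
* If the value is less than $g^{-3}$, every $s$–$t$ cut has more than $g$ cut edges at some vertex.

The same gap holds for min-max correlation clustering with unit weights and no required pairs.

### 5.1 A system of Boolean constraints

Fix an order on every alphabet. Call a set of labels *small* if it has at most $g$ elements. Define the *roots* of a vertex as follows.

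* The only root of $v\in U'$ is $\Sigma_v$.
* The roots of $u\in U$ are the sets $\pi_e^{-1}(B)$, over all edges $e=uv$ and all small $B\subseteq\Sigma_v$.

A *prefix* of $x$ is an initial segment of a root of $x$. It may be empty or the whole root.

Create one Boolean variable $[x,A]$ for every set $A\subseteq\Sigma_x$ that can be written as $P\cup S$, with $P$ a prefix of $x$ and $|S|\le g+1$. Its intended meaning is that the label of $x$ lies in $A$. In particular, all roots and all small sets have variables. Add two more variables $s$ and $t$.

The following pairs of variables are **tied**:

* $[x,\emptyset]$ and $t$, for every $x$;
* $[v,\Sigma_v]$ and $s$, for every $v\in U'$;
* $[v,B]$ and $[u,\pi_e^{-1}(B)]$, for every edge $e=uv$ and every small $B\subseteq\Sigma_v$.

An assignment is *admissible* if $s=1$, $t=0$, and tied variables are equal.

A **star** consists of a centre variable and $g+1$ leaf variables. Its *load* under an assignment is the number of leaves whose value differs from the centre. We create two families of stars.

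* **Conflict stars.** For every $u\in U$ and all pairwise disjoint nonempty small sets $B_1,\dots,B_{g+1}\subseteq\Sigma_u$, there is a star with centre $[u,\emptyset]$ and leaves $[u,B_i]$. These play the role of the scenarios of [KZ10].
* **Descent stars.** For every $x$, every prefix $P$ of $x$, and every $S\subseteq\Sigma_x\setminus P$ with $|S|=g+1$, there is a star with centre $[x,P\cup S]$ and leaves $[x,P\cup(S\setminus\{a\})]$ for $a\in S$.

**Lemma 11.** If the Label Cover value is 1, some admissible assignment gives every star load at most 1.

*Proof.* Take a labeling $(a_x)$ that satisfies all edges, and set $[x,A]=1$ exactly when $a_x\in A$. With $s=1$ and $t=0$, this is admissible. In a conflict star, at most one $B_i$ contains $a_u$. In a descent star, the leaf for $a$ differs from the centre only if $a=a_x$. ∎

**Lemma 12.** If an admissible assignment gives every star load at most $g$, the Label Cover value is at least $g^{-3}$.

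*Proof.* Call $A$ *true at $x$* if $[x,A]=1$. The empty set is never true.

We first show that every true root contains a small true set. Maintain a true set $P\cup S$ inside the root, where $P$ is an initial segment of the root, and $S$ is small and disjoint from $P$. Initially $P$ is the whole root and $S=\emptyset$.

While $P$ is nonempty, move its last element into $S$. This does not change the union. If now $|S|=g+1$, the descent star for $(P,S)$ has a true centre and load at most $g$, so it has a true leaf. Remove the corresponding element from $S$. This restores the invariant. When $P$ is empty, $S$ is the required small true set.

For each $v\in U'$, the root $\Sigma_v$ is true. So we can choose a small true set $B_v\subseteq\Sigma_v$.

For each $u\in U$, choose a maximal family of pairwise disjoint small true sets, and let $L_u$ be its union. The family has at most $g$ members, since otherwise a conflict star would have load $g+1$. Hence $|L_u|\le g^2$. By maximality, $L_u$ meets every small set that is true at $u$.

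Consider an edge $e=uv$. The root $\pi_e^{-1}(B_v)$ is true at $u$, because its variable is tied to $[v,B_v]$. It contains a small true set, and that set meets $L_u$. So some $a\in L_u$ satisfies $\pi_e(a)\in B_v$.

Now label each $u$ uniformly from $L_u$ and each $v$ uniformly from $B_v$, independently. Every edge is satisfied with probability at least $g^{-3}$. ∎

### 5.2 The graph

**Proof of Proposition 10.** Create a vertex for each variable. For each star, create a fresh copy of $K_{1,g+1}$, and tie its centre and leaves to the corresponding variable vertices. Realize every tie, old or new, by $2g+1$ paths of length two with fresh middle vertices. The graph is simple and unweighted.

Suppose the value is 1. Take the assignment from Lemma 11, extend it along the ties to all vertices, and cut between the values 0 and 1. No edge of a tie is cut, and each copy of $K_{1,g+1}$ has at most one cut edge. These copies are vertex-disjoint, so every vertex has at most one cut edge.

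Conversely, suppose an $s$–$t$ cut has at most $g$ cut edges at every vertex. It cannot separate two tied vertices. If it did, all $2g+1$ paths between them would be cut, and one of the two would have at least $g+1$ cut edges. So giving value 1 to the side of $s$ defines an admissible assignment. The load of a star equals the number of cut edges in its copy, which is at most $g$. By Lemma 12, the value is at least $g^{-3}$.

For correlation clustering, make all these edges positive. Add $2g+1$ new vertices, each joined to $s$ by a positive edge and to $t$ by a negative edge. If the value is 1, placing them with $s$ creates no disagreement. Any clustering that puts $s$ and $t$ together has a disagreement on each new path, and hence more than $g$ disagreements at $s$ or at $t$. So a clustering of cost at most $g$ separates $s$ from $t$. The cluster of $s$ then gives an $s$–$t$ cut of the original graph with at most $g$ cut edges at each vertex.

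It remains to count. Each alphabet has at most $(R+1)^g$ small subsets. So there are at most $M(R+1)^{g+1}$ prefixes, and $O(M(R+1)^{2g+2})$ variables, ties between variables, and descent stars. There are at most $M(R+1)^{g(g+1)}$ conflict stars. Each star or tie adds $O(g^2)$ vertices and edges. ∎

**Proof of Theorem 2.** Take $\eta=1/(2g^3)$. By Proposition 10, a $g$-approximation on the resulting $n$-vertex graph decides whether the formula is satisfiable.

For part 1, use [MR10]. Then $g^2\log(R+1)\le g^{O(1)}$ for $g\geq2$. Choose $g=\lfloor(\log\nu)^\delta\rfloor$, where the constant $\delta>0$ is small enough that this quantity is $O(\log\nu)$. The reduction takes polynomial time, and $g\ge(\log n)^{\delta/2}$ for large $\nu$.

For part 2, use parallel repetition with $g=\lceil\sqrt{\log\nu}\,\rceil$. Both $\log M$ and $g^2\log(R+1)$ are $O(\log\nu\log\log\nu)$. So the size and running time of the reduction are $\nu^{O(\log\log\nu)}$. Moreover,
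$$\frac{\log n}{\log\log n}=O(\log\nu)=O(g^2).$$
Hence $\kappa\sqrt{\log n/\log\log n}\le g$ for a sufficiently small constant $\kappa>0$. ∎
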